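\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,bm}
\usepackage{enumerate}
\usepackage[centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\lm}{\mathcal L}
\newcommand{\cp}{\mathcal P}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bg}{\bm{\gamma}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Khintchine-type theorems for moving targets]{Quantitative Khintchine-type theorems for moving targets on $\T^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ be a non-increasing function and let $\{\gamma_q\}$ be an arbitrary sequence of real numbers. We prove that if $\sum\psi(q)$ diverges, then for almost every $x$ the inequality $\|qx-\gamma_q\|<\psi(q)$ has infinitely many solutions. This settles the moving target conjecture of Hauke and Ram\'irez. We also count the solutions, with the error term that Schmidt obtained for $\gamma_q=0$. Both statements come from a theorem on $\T^d$ in which the targets may be hyperrectangles or hyperboloids, and their centers may depend on the point in a triangular way. As applications, we obtain a quantitative recurrence theorem for skew products over rotations and a Jarn\'ik-type theorem for moving targets.
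\end{abstract}
\maketitle

\section{Introduction}
Let $\T=\R/\Z$, let $\|\cdot\|$ be the distance to the nearest integer, and let $\lm$ be the Lebesgue measure. By Kronecker's theorem, every irrational $x$ and every $\gamma\in\T$ satisfy
\[\liminf_{q\to\infty}\|qx-\gamma\|=0.\]
The speed of approximation for a typical $x$ was found by Khintchine for $\gamma=0$ and by Sz\"usz in general. In its usual modern form, their result reads as follows.

\begin{thm}[\cite{Kh,Sz}]\label{t:KS}
Let $\gamma\in\T$ and let $\psi\colon\N\to(0,1/2]$ be non-increasing. The set of $x\in\T$ such that $\|qx-\gamma\|<\psi(q)$ for infinitely many $q$ is null if $\sum\psi(q)<\infty$, and has full measure otherwise.
\end{thm}

\noindent Schmidt then counted the solutions. Write $\Psi(Q)=\sum_{q\le Q}2\psi(q)$.

\begin{thm}[\cite{Sc60,Sc64}]\label{t:Schmidt}
In the divergence case of Theorem \ref{t:KS}, for every $\eps>0$ and almost every $x$,
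\[\#\{q\le Q:\|qx-\gamma\|<\psi(q)\}=\Psi(Q)+O\big(\Psi(Q)^{1/2+\eps}\big).\]
For $\gamma=0$, the error term is $O\big(\Psi(Q)^{1/2}(\log\Psi(Q))^{2+\eps}\big)$.
\end{thm}

These theorems describe the visits of the orbit $\{qx\}$ to a target that shrinks around a fixed center. If the center is allowed to move along a sequence $\{\gamma_q\}\subset\T$, one is led to the $\limsup$ set
\[W(\psi,\{\gamma_q\}):=\bigcap_{N\ge1}\bigcup_{q\ge N}E_q,\qquad E_q:=\{x\in\T:\|qx-\gamma_q\|<\psi(q)\}.\]
Since $\lm(E_q)=2\psi(q)$, this set is null when $\sum\psi(q)$ converges. Hauke and Ram\'irez predicted that the motion of the center does not matter in the divergence case either.

\begin{conj}[\cite{HR}; see also \cite{MR}]
If $\psi$ is non-increasing and $\sum\psi(q)=\infty$, then $W(\psi,\{\gamma_q\})$ has full measure for every sequence $\{\gamma_q\}$.
\end{conj}

The strongest results towards the conjecture that we know of are due to Michaud and Ram\'irez \cite{MR}. They proved it when $\gamma_q$ takes finitely many values, and for arbitrary centers under an extra divergence hypothesis on $\psi$. The obstacle is visible in the classical overlap estimate
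\[\lm(E_q\cap E_r)\le\lm(E_q)\lm(E_r)+\frac{\gcd(q,r)}{q}\lm(E_q).\]
Summing the last term over $r<q$ produces the divisor function of $q$, which is too large when $\sum\psi(q)$ diverges slowly. For $\gamma_q=0$ the loss is real, and it is avoided by discarding the fractions $a/q$ that are far from being reduced. For a fixed $\gamma$, the rational approximations of $\gamma$ indicate what to discard. An arbitrary sequence of centers comes with no such arithmetic structure.

Targets with a varying center also occur in quantitative recurrence, where the center is the initial point itself. He and Liao \cite{HL} considered piecewise expanding maps $T$ of $[0,1]^d$ with an exponentially mixing invariant measure of sufficiently regular density, and hyperrectangles or hyperboloids $H_n$. They showed that the set of $\bx$ with $T^n\bx\in\bx+H_n$ infinitely often obeys a zero-one law governed by the sum of the volumes of $H_n$. Their key idea, which builds on \cite{HLSW,KKP}, is to localize until the center of the target is frozen, and then to pass from one scale of localization to another. They apply it to auxiliary sets $\hat E_n$, whose correlations are estimated in two separate ranges.

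In this paper we prove the conjecture by a loosely analogous argument. Rotations are not mixing, so the estimates of \cite{HL} cannot be used, and $\gamma_q$ has no continuity in $q$ that would freeze it. The new point is that excessive overlaps do the freezing. If many of the sets $E_q$ overlap abnormally, then, up to a linear function of $q$, the centers are essentially constant on a dense part of a short window of denominators. This property passes from each window length to the next with no loss, and in the end it forces the overlaps to occur at very few points. These are the points that we discard.

We now fix notation. We write $\lm^d$ for the $d$-dimensional Lebesgue measure, $\#A$ for the cardinality of $A$, and $\langle x\rangle$ for the representative of $x$ modulo $1$ in $[-1/2,1/2)$. Constants implied by $\ll$ depend at most on $d$. In an asymptotic formula that holds almost everywhere, the implied constant may depend on the point and on all the data. The shapes and the centers of our targets are described by two definitions. The first is essentially Gallagher's property P \cite{Ga}.

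\begin{defn}[Solid set]
A Borel set $H\subset[-1/2,1/2]^d$ is solid if $\bz'\in H$ whenever $\bz\in H$ and $|z_i'|\le|z_i|$ for $1\le i\le d$.
\end{defn}

\begin{defn}[Triangular map]
A Borel map $\bg\colon\T^d\to\T^d$ is triangular if, for each $i$, the $i$-th coordinate of $\bg(\bx)$ depends only on $x_1,\dots,x_{i-1}$. In particular, its first coordinate is constant.
\end{defn}

Constant maps are triangular. Given solid sets $H_q$ and triangular maps $\bg_q=(\gamma_{q,1},\dots,\gamma_{q,d})$, let
\[N(\bx,Q):=\#\{q\le Q:q\bx\in\bg_q(\bx)+H_q\pmod{\Z^d}\}.\]
The following is the main theorem of the paper.

\begin{thm}\label{t:main}
Let $\{H_q\}$ be any sequence of solid sets and let $\{\bg_q\}$ be any sequence of triangular maps.
\begin{enumerate}[\upshape(1)]
\item If $\sum\lm^d(H_q)<\infty$, then $N(\bx,Q)$ is bounded in $Q$ for almost every $\bx\in\T^d$.
\item Let $\varphi\colon\N\to(0,1]$ be non-increasing, with $\lm^d(H_q)\le\varphi(q)$ for all $q$ and $\Phi(Q):=\sum_{q\le Q}\varphi(q)\to\infty$. Then, for every $\eps>0$ and almost every $\bx\in\T^d$,
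\begin{equation}\label{eq:main}
N(\bx,Q)=\sum_{q\le Q}\lm^d(H_q)+O\big(\Phi(Q)^{1/2}(\log\Phi(Q))^{2+\eps}\big).
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
The sets $H_q$ need not be nested. If their volumes are non-increasing and have divergent sum, one takes $\varphi(q)=\lm^d(H_q)$. Some regularity of the volumes is necessary, by the example of Duffin and Schaeffer \cite{DS}. Nor can $\gamma_{q,i}$ depend freely on $x_i$, as the example $\gamma_q(x)=qx+1/2$ shows.
\end{rem}

For $d=1$ we obtain the conjecture in a quantitative form.

\begin{thm}\label{t:conj}
Let $\psi\colon\N\to(0,1/2]$ be non-increasing with $\sum\psi(q)=\infty$, and let $\{\gamma_q\}\subset\T$ be arbitrary. Then $\lm(W(\psi,\{\gamma_q\}))=1$. Moreover, for every $\eps>0$ and almost every $x$,
\[\#\{q\le Q:\|qx-\gamma_q\|<\psi(q)\}=\Psi(Q)+O\big(\Psi(Q)^{1/2}(\log\Psi(Q))^{2+\eps}\big).\]
\end{thm}

Hyperrectangles and hyperboloids give the weighted and the multiplicative versions.

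\begin{thm}\label{t:shapes}
Let $\gamma_{q,i}\in\T$ be arbitrary, where $q\in\N$ and $1\le i\le d$.
\begin{enumerate}[\upshape(1)]
\item Let $\psi_1,\dots,\psi_d\colon\N\to(0,1/2]$ have a non-increasing product. The set of $\bx\in\T^d$ such that
\[\|qx_i-\gamma_{q,i}\|<\psi_i(q)\quad(1\le i\le d)\]
for infinitely many $q$ is null if $\sum\psi_1(q)\cdots\psi_d(q)<\infty$, and has full measure otherwise.
\item Let $\{\delta_q\}\subset(0,2^{-d}]$ be non-increasing. The set of $\bx\in\T^d$ such that
\[\|qx_1-\gamma_{q,1}\|\cdots\|qx_d-\gamma_{q,d}\|<\delta_q\]
for infinitely many $q$ is null if $\sum\delta_q(-\log\delta_q)^{d-1}<\infty$, and has full measure otherwise.
\end{enumerate}
In both divergence cases, the number of solutions satisfies \eqref{eq:main} with $\varphi(q)$ equal to the volume of the $q$-th target.
\end{thm}

\begin{rem}
The zero-one law in item (2) is due to Gallagher \cite{Ga} when the centers are $0$, and to Chow and Technau \cite{CT} when they do not depend on $q$.
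\end{rem}

Centers that depend on the point let us treat the recurrence problem of \cite{HL} for a family of non-mixing maps. Given Borel maps $f_i\colon\T^{i-2}\to\T$ for $3\le i\le d$ and $\alpha\in\T$, define $T_\alpha\colon\T^d\to\T^d$ by
\[T_\alpha\bx=\big(x_1+\alpha,\ x_2+x_1,\ x_3+x_2+f_3(x_1),\ \dots,\ x_d+x_{d-1}+f_d(x_1,\dots,x_{d-2})\big).\]

\begin{thm}\label{t:skew}
Let $\{H_n\}$ be solid sets with non-increasing volumes. For almost every $\alpha$, the set of $\bx\in\T^d$ such that $T_\alpha^n\bx\in\bx+H_n$ for infinitely many $n$ is null if $\sum\lm^d(H_n)<\infty$, and has full measure otherwise. In the latter case, the number of such $n\le Q$ satisfies \eqref{eq:main} with $\varphi(n)=\lm^d(H_n)$.
\end{thm}

Finally, we determine the $s$-dimensional Hausdorff measure $\mathcal H^s$ of $W(\psi,\{\gamma_q\})$.

\begin{thm}\label{t:Hausdorff}
Let $0<s<1$, let $\psi\colon\N\to(0,1/2]$ be non-increasing, and let $\{\gamma_q\}\subset\T$ be arbitrary. Then
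\[\mathcal H^s(W(\psi,\{\gamma_q\}))=\begin{cases}
0&\text{if }\sum_{q=1}^\infty q^{1-s}\psi(q)^s<\infty,\\
\infty&\text{if }\sum_{q=1}^\infty q^{1-s}\psi(q)^s=\infty.
\end{cases}\]
\end{thm}

Section \ref{s:main} derives Theorem \ref{t:main} from a counting statement, Proposition \ref{p:key}. There we construct the auxiliary sets (Section \ref{s:aux}), bound their correlations (Section \ref{s:corr}), and finish with a variance estimate (Section \ref{s:end}). Proposition \ref{p:key} is proved by the freezing argument in Section \ref{s:key}, which can be read independently. Theorems \ref{t:conj}--\ref{t:skew} are deduced in Section \ref{s:cor}, and Theorem \ref{t:Hausdorff} in Section \ref{s:Hausdorff}.

\section{Proof of Theorem \ref{t:main}}\label{s:main}
Put $t_{q,i}(\bx)=\langle qx_i-\gamma_{q,i}(\bx)\rangle$, which depends only on $x_1,\dots,x_i$, and let
\[E_q:=\{\bx\in\T^d:(t_{q,1}(\bx),\dots,t_{q,d}(\bx))\in H_q\}.\]
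A solid set is invariant under changes of sign of the coordinates, so $N(\bx,Q)=\sum_{q\le Q}\chi_{E_q}(\bx)$.

\subsection{Convergence part}
When $x_1,\dots,x_{i-1}$ are fixed, so is $\gamma_{q,i}(\bx)$. The map $x_i\mapsto t_{q,i}(\bx)$ then sends the Lebesgue measure on $\T$ to that on $[-1/2,1/2)$. Integrating in the order $x_d,\dots,x_1$ gives
\begin{equation}\label{eq:measure}
\lm^d(E_q)=\lm^d(H_q).
\end{equation}
Item (1) follows from the Borel--Cantelli lemma.

\subsection{Divergence part}
We first regularize $\varphi$. Let $\tilde\varphi(q)=\max_{r\le q}(r/q)^2\varphi(r)$. Then $\varphi\le\tilde\varphi\le1$, the function $\tilde\varphi$ is non-increasing, and $q^2\tilde\varphi(q)$ is non-decreasing. Since $r^2\varphi(r)\le2\sum_{n\le r}n\varphi(n)$,
\[\sum_{q\le Q}\tilde\varphi(q)\le2\sum_{n\le Q}n\varphi(n)\sum_{q\ge n}q^{-2}\le4\Phi(Q).\]
We may therefore replace $\varphi$ by $\tilde\varphi$, and assume that
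\begin{equation}\label{eq:regular}
\varphi(r)\le(q/r)^2\varphi(q)\quad\text{and}\quad r\varphi(r)\le\Phi(q)\qquad\text{for }r\le q,
\end{equation}
the second inequality being a consequence of monotonicity. For the rest of this section, set
\[\eta=\frac1{432}\qquad\text{and}\qquad P_q=(\Phi(q)+2)^{2/\eta}.\]

The next proposition is the heart of the paper. It says that, whatever the shifts are, few shifted fractions have an abnormally close neighbor with a coprime denominator.

\begin{prop}\label{p:key}
Let $U\in\N$, $\eps>0$ and $\gamma_1,\dots,\gamma_U\in\T$. Let $\cp$ be the set of pairs $(u,y)\in\{1,\dots,U\}\times\T$ such that $uy=\gamma_u$ and
\[\|vy-\gamma_v\|\le\eps/u\quad\text{for some }1\le v\le U\text{ with }\gcd(u,v)=1.\]
Then
\[\#\cp\le14\,(\eps+U^{-1})^{1/108}\,U^2.\]
\end{prop}

We assume it for now and prove it in Section \ref{s:key}.

\subsubsection{The auxiliary sets $\hat E_q$}\label{s:aux}
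We begin in dimension one, with a sequence $\gamma=\{\gamma_q\}\subset\T$. Let
\[X_q=\{y\in\T:qy=\gamma_q\},\qquad t_q(x)=\langle qx-\gamma_q\rangle,\qquad y_q(x)=x-t_q(x)/q.\]
The map $x\mapsto(y_q(x),t_q(x))$ is a bijection from $\T$ to $X_q\times[-1/2,1/2)$. It sends $\lm$ to the product of the uniform probability on the $q$ points of $X_q$ with the Lebesgue measure. For a divisor $g$ of $q$, put $m(q,g)=\min\{g,q/g\}$ and
\[X_q(g)=\big\{y\in X_q:\|ry-\gamma_r\|\le\sqrt g/q\text{ for some }r<q\text{ with }\gcd(q,r)=g\big\}.\]
The set to be discarded is
\[Z_q(\gamma):=\bigcup_{\substack{g\mid q\\ m(q,g)>P_q}}\big\{x\in\T:y_q(x)\in X_q(g),\ |t_q(x)|\le m(q,g)^\eta\varphi(q)\big\}.\]

\begin{rem}
If all the centers are $0$ and $1<g<q$, then $X_q(g)$ consists of the fractions $a/q$ with $(q/g)\mid a$. Thus the removal of $Z_q(\gamma)$ takes the place of Schmidt's device \cite{Sc60} of bounding $\gcd(a,q)$.
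\end{rem}

\begin{lem}\label{l:removed}
There is an absolute constant $c_1$ such that $\sum_{q\ge1}\lm(Z_q(\gamma))\le c_1$ for every sequence $\gamma$.
\end{lem}
\begin{proof}
Let $Q\ge1$ be a power of $2$, let $g\le2Q$, and put $m_g=\min\{g,2Q/g\}$. Apply Proposition \ref{p:key} with $U=\lfloor2Q/g\rfloor$, $\eps=g^{-1/2}$ and the shifts $\gamma_g,\gamma_{2g},\dots,\gamma_{Ug}$. If $q=gu\le2Q$ and $y\in X_q(g)$, then $(u,gy)\in\cp$, with $v=r/g$. The map $y\mapsto gy$ is $g$-to-one and $\eps+U^{-1}\le3m_g^{-1/2}$. Hence
\[\sum_{q\le2Q,\ g\mid q}\#X_q(g)\ll\frac{Q^2}{g}\,m_g^{-2\eta}.\]
For $Q\le q<2Q$ we have $m(q,g)\le m_g$ and $P_q\ge P_Q$. Consequently,
\[\begin{split}
\sum_{Q\le q<2Q}\lm(Z_q(\gamma))&\le\sum_{g:\,m_g>P_Q}\frac{2m_g^\eta\varphi(Q)}{Q}\sum_{q\le2Q,\ g\mid q}\#X_q(g)\\
&\ll Q\varphi(Q)\bigg(\sum_{g>P_Q}g^{-1-\eta}+(2Q)^{-\eta}\sum_{g<2Q/P_Q}g^{-1+\eta}\bigg)\\
&\ll Q\varphi(Q)P_Q^{-\eta}=\frac{Q\varphi(Q)}{(\Phi(Q)+2)^2}.
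\end{split}\]
The sequence $\varphi(q)(\Phi(q)+2)^{-2}$ is non-increasing, and its sum is at most $\int_0^\infty(s+2)^{-2}\,\mathrm ds=1/2$. The lemma follows by Cauchy condensation.
\end{proof}

Returning to $\T^d$, let $Z_{q,i}$ be the set of $\bx$ such that $x_i\in Z_q(\gamma)$ for the sequence $\gamma=\{\gamma_{n,i}(\bx)\}_{n\ge1}$. It is defined by finitely many Borel conditions on $x_1,\dots,x_i$. Define
\[\hat E_q:=E_q\setminus\bigcup_{i=1}^dZ_{q,i}.\]
Fixing $x_1,\dots,x_{i-1}$ freezes the whole sequence $\{\gamma_{n,i}(\bx)\}_{n\ge1}$. So Lemma \ref{l:removed} and Fubini's theorem give
\begin{equation}\label{eq:removed}
\sum_{q\ge1}\lm^d(E_q\setminus\hat E_q)\le dc_1.
\end{equation}

\subsubsection{Estimating the measure of $\hat E_q\cap\hat E_r$ for $r<q$}\label{s:corr}
Fix $r<q$ and write
\[g=\gcd(q,r),\qquad q=gu,\qquad r=gv,\qquad m=\min\{g,u\}.\]
We distinguish two ranges, and in each we define a measure $\omega$ on $[-1/2,1/2]$ of total mass $1/u$. If $m\le P_q$, let $\omega$ be the point mass $1/u$ at $0$. If $m>P_q$, let $\omega$ have constant density
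\[M:=\max\Big\{\sqrt g,\ \frac1{vm^\eta\varphi(q)}\Big\}\]
on the interval of length $1/(uM)$ centered at $0$. In both ranges put $\nu=\lm|_{[-1/2,1/2]}+\omega$. Note that $\nu$ does not depend on the centers.

\begin{lem}\label{l:one}
For every sequence $\gamma\subset\T$ and all intervals $I,I'\subset[-1/2,1/2]$ that are symmetric about $0$,
\[\lm\big(\{x\notin Z_q(\gamma):t_q(x)\in I,\ t_r(x)\in I'\}\big)\le\lm(I)\,\nu(I').\]
\end{lem}
\begin{proof}
Denote the set on the left by $A$, and the lengths of $I$ and $I'$ by $\ell$ and $\ell'$. We may assume that $A\ne\emptyset$, so that $0\in I'$. Fix $t\in I$. As $y$ runs over $X_q$, the point $r(y+t/q)-\gamma_r$ runs $g$ times over a coset of $u^{-1}\Z/\Z$. At most $u\ell'+1$ points of this coset have their representative in $I'$. Hence $\lm(A)\le\ell g(u\ell'+1)/q=\ell\ell'+\ell/u$. The same argument applies with $q$ and $r$ exchanged, so
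\begin{equation}\label{eq:overlap}
\lm(A)\le\ell\ell'+\min\{\ell/u,\ \ell'/v\}.
\end{equation}
This proves the lemma when $m\le P_q$.

Let $m>P_q$. Then $\omega(I')=\min\{1/u,M\ell'\}$, and by \eqref{eq:overlap} it suffices to show that
\begin{equation}\label{eq:either}
1/u\le M\ell'\quad\text{or}\quad1/v\le M\ell.
\end{equation}
Take $x\in A$. If $|t_q(x)|>m^\eta\varphi(q)$, then $\ell>m^\eta\varphi(q)$ and so $1/v\le M\ell$. Otherwise $y_q(x)\notin X_q(g)$, because $x\notin Z_q(\gamma)$. In that case
\[\frac{\sqrt g}q<\|ry_q(x)-\gamma_r\|=\Big\|t_r(x)-\frac rqt_q(x)\Big\|\le\frac{q\ell'+r\ell}{2q}.\]
Thus $q\ell'>\sqrt g$ or $r\ell>\sqrt g$. The first inequality gives $1/u=g/q<\sqrt g\,\ell'$, and the second gives $1/v=g/r<\sqrt g\,\ell$. This proves \eqref{eq:either}.
\end{proof}

The bound in Lemma \ref{l:one} has product form, so it can be applied to one coordinate at a time.

\begin{lem}\label{l:corr}
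We have $\lm^d(\hat E_q\cap\hat E_r)\le\lm^d(H_q)\lm^d(H_r)+\Delta(q,r)$, where
\[\Delta(q,r):=\frac{\varphi(q)}u\bigg(d\min\Big\{1,\Big(\frac uv\Big)^3\Big(\frac{P_q}m\Big)^\eta\Big\}+\frac{2^d}u\bigg).\]
\end{lem}
\begin{proof}
For $0\le k\le d$, let $J_k$ be the integral of
\[\chi_{H_q}(t_{q,1},\dots,t_{q,k},z_{k+1},\dots,z_d)\,\chi_{H_r}(t_{r,1},\dots,t_{r,k},z'_{k+1},\dots,z'_d)\prod_{i\le k}(1-\chi_{Z_{q,i}})\]
with respect to $\lm$ in each of $x_1,\dots,x_k,z_{k+1},\dots,z_d$, and with respect to $\nu$ in each of $z'_{k+1},\dots,z'_d$. Then
\[J_d=\lm^d(\hat E_q\cap E_r)\qquad\text{and}\qquad J_0=\lm^d(H_q)\,\nu^{\otimes d}(H_r).\]
For $k\ge1$, fix all the variables of $J_k$ except $x_k$. The centers $\gamma_{n,k}$ are now frozen, and so are $t_{q,i}$, $t_{r,i}$ and $\chi_{Z_{q,i}}$ for $i<k$. The sections of the solid sets $H_q$ and $H_r$ in the $k$-th direction are symmetric intervals, possibly empty. Lemma \ref{l:one} therefore gives $J_k\le J_{k-1}$, and hence
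\[\lm^d(\hat E_q\cap\hat E_r)\le\lm^d(H_q)\,\nu^{\otimes d}(H_r).\]

Expand $\nu^{\otimes d}(H_r)$ into $2^d$ terms. The term without $\omega$ equals $\lm^d(H_r)$. Each term with at least two factors $\omega$ is at most $u^{-2}$. Each of the $d$ terms with exactly one factor $\omega$ is at most $1/u$, which suffices when $m\le P_q$. When $m>P_q$, such a term is also at most $M\varphi(r)$, and \eqref{eq:regular} gives
\[uM\varphi(r)=\frac uv\max\Big\{\frac{r\varphi(r)}{\sqrt g},\ \frac{\varphi(r)}{m^\eta\varphi(q)}\Big\}\le\Big(\frac uv\Big)^3\frac{\max\{\Phi(q),1\}}{m^\eta}\le\Big(\frac uv\Big)^3\Big(\frac{P_q}m\Big)^\eta.\]
Since $\lm^d(H_q)\le\varphi(q)$, the lemma follows.
\end{proof}

\subsubsection{End of the proof of Theorem \ref{t:main}}\label{s:end}
The divisor function is now replaced by the truncated version
\[\tau^*(q):=\sum_{k\mid q}w_q(k),\qquad w_q(k):=\min\{1,(P_q/k)^{\eta/6}\}.\]

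\begin{lem}\label{l:sum}
For all $q,Q\in\N$,
\[\sum_{r<q}\Delta(q,r)\ll\varphi(q)\tau^*(q)\qquad\text{and}\qquad\sum_{q\le Q}\varphi(q)\tau^*(q)\ll\Phi(Q)\log(\Phi(Q)+2).\]
\end{lem}
\begin{proof}
Fix $g\mid q$, which fixes $u$ and $m$. Since $\min\{1,a\}\le a^{1/6}$ and $\sum_{v<u}(u/v)^{1/2}\le2u$,
\[\frac1u\sum_{v<u}\min\Big\{1,\Big(\frac uv\Big)^3\Big(\frac{P_q}m\Big)^\eta\Big\}\le2w_q(m)\le2w_q(g)+2w_q(u).\]
Also $\sum_{v<u}u^{-2}\le1/u\le w_q(u)$. Summing over $g\mid q$ proves the first estimate. For the second, monotonicity gives $\sum_{j\le Q/k}\varphi(jk)\le\Phi(Q)/k$, and $w_q\le w_Q$ for $q\le Q$. Hence
\[\sum_{q\le Q}\varphi(q)\tau^*(q)\le\Phi(Q)\sum_{k\ge1}\frac{w_Q(k)}k\ll\Phi(Q)\log P_Q.\qedhere\]
\end{proof}

We use the standard quantitative form of the Borel--Cantelli lemma.

\begin{lem}[{\cite[Lemma 1.5]{Ha}}]\label{l:Harman}
Let $F_q$ be non-negative measurable functions on a probability space. Let $0\le a_q\le b_q$ be real numbers with $B(Q):=\sum_{q\le Q}b_q\to\infty$. Suppose that, for some constant $C$ and all integers $0\le Q_1<Q_2$,
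\[\int\bigg(\sum_{Q_1<q\le Q_2}(F_q-a_q)\bigg)^2\le C\sum_{Q_1<q\le Q_2}b_q.\]
Then, for every $\eps>0$, almost everywhere
\[\sum_{q\le Q}F_q=\sum_{q\le Q}a_q+O\Big(B(Q)^{1/2}(\log(B(Q)+2))^{3/2+\eps}+\max_{q\le Q}a_q\Big).\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{t:main} (2) modulo Proposition \ref{p:key}]
Take $F_q=\chi_{\hat E_q}$, $a_q=\lm^d(H_q)$ and $b_q=\varphi(q)\tau^*(q)$. Since $\tau^*\ge1$, we have $a_q\le b_q$ and $B(Q)\to\infty$. Let $q$ and $r$ range over $(Q_1,Q_2]$, and put $V=\sum_qa_q$. By \eqref{eq:measure}, \eqref{eq:removed} and Lemmas \ref{l:corr} and \ref{l:sum}, there is $c_2=c_2(d)$ such that
\[\sum_q\lm^d(\hat E_q)\ge V-dc_1\qquad\text{and}\qquad\sum_{q,r}\lm^d(\hat E_q\cap\hat E_r)\le V+V^2+c_2\sum_qb_q.\]
Therefore,
\[\int\Big(\sum_qF_q-V\Big)^2\mathrm d\lm^d\le V+V^2+c_2\sum_qb_q-2V(V-dc_1)+V^2\ll\sum_qb_q.\]
Lemma \ref{l:Harman} applies, and $B(Q)\ll\Phi(Q)\log(\Phi(Q)+2)$ by Lemma \ref{l:sum}. This proves \eqref{eq:main} with $\sum_{q\le Q}\chi_{\hat E_q}(\bx)$ in place of $N(\bx,Q)$. By \eqref{eq:removed}, almost every $\bx$ lies in only finitely many of the sets $E_q\setminus\hat E_q$. So the two counts differ by a bounded amount.
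\end{proof}

\section{Proof of Proposition \ref{p:key}}\label{s:key}
If $uy=\gamma_u$ and $\|vy-\gamma_v\|\le\eps/u$, then
\begin{equation}\label{eq:relation}
\|v\gamma_u-u\gamma_v\|\le\eps.
\end{equation}
Linear sequences $\gamma_u=u\xi$ satisfy \eqref{eq:relation} for all pairs, and the corresponding coincidences all take place at the single point $\xi$. We show that if \eqref{eq:relation} holds for many pairs, then a large part of the sequence is of this kind, up to a small integer factor.

\begin{rem}
Relations like \eqref{eq:relation} appear in the symmetry argument of Green and Tao \cite{GT08}, and in the work of Matom\"aki, Radziwi{\l}{\l} and Tao \cite{MRT} and Walsh \cite{Wa} on Fourier uniformity. We need a bound that is polynomial in $\eps$ even when $\eps$ is fixed and $U\to\infty$. The argument passes through an unbounded number of scales, so it must not lose any density from one scale to the next.
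\end{rem}

\subsection{Two elementary lemmas}
A \emph{window of length $D$} is a set of $D$ consecutive integers. The first lemma is a form of Vinogradov's lemma; compare \cite[Lemma 3.2]{GT12}.

\begin{lem}\label{l:Vin}
Let $0<\sigma\le1$ and $\sigma D\ge4$, and let $J$ be a subset of a window of length $D$ with $\#J\ge\sigma D$. Suppose that $\theta\in\R$ satisfies $\|(j-j')\theta\|\le\kappa$ for all $j,j'\in J$.
\begin{enumerate}[\upshape(1)]
\item If $\kappa\le\sigma/8$ and $|\theta|\le\sigma/8$, then $|\theta|\le4\kappa/(\sigma D)$.
\item If $\kappa\le\sigma^2/16$, then $\|b\theta\|\le8\kappa/(\sigma^2D)$ for some integer $1\le b\le2/\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Assume $\theta\ne0$, and cover the window by at most $2D|\theta|+1$ real intervals of length $1/(2|\theta|)$. If $j,j'\in J$ lie in the same interval, then $|(j-j')\theta|=\|(j-j')\theta\|\le\kappa$. So each interval contains at most $\kappa/|\theta|+1$ elements of $J$, and
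\[\sigma D\le2D\kappa+2D|\theta|+1+\frac\kappa{|\theta|}\le\frac34\sigma D+\frac\kappa{|\theta|}.\]

(2) Two distinct elements of $J$ differ by some $b\le D/(\sigma D-1)\le2/\sigma$. Put $\theta'=\langle b\theta\rangle$. Then $|\theta'|\le\kappa$, and $\|(j-j')\theta'\|\le2\kappa/\sigma\le\sigma/8$ for $j,j'\in J$. Now apply (1) to $\theta'$.
\end{proof}

By a \emph{graph} we mean a set $G\subset\{1,\dots,U\}^2$, viewed as a bipartite graph. If $(u,v)\in G$, then $u$ is a left vertex, $v$ is a right vertex, and they are neighbors. We call $G$ \emph{$L$-robust} if it is non-empty, every left or right vertex has at least $U/L$ neighbors, and every right vertex $v$ satisfies $v\ge U/L$. Such a graph has at least $U/L$ right vertices.

\begin{lem}\label{l:graph}
Let $L\ge1$.
\begin{enumerate}[\upshape(1)]
\item Every graph with at least $3U^2/L$ edges contains an $L$-robust graph.
\item Let $S$ be a non-empty set of right vertices of an $L$-robust graph, and let $D\le U$ be a positive integer. Then some window of length $D$ contains a left vertex $u_0$ and a set $B$ of at least $D/(8L^2)$ left vertices, each of which shares with $u_0$ at least $\#S/(8L^2)$ neighbors in $S$.
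\end{enumerate}
\end{lem}
\begin{proof}
(1) Deleting the right vertices $v<U/L$ removes fewer than $U^2/L$ edges. Then delete vertices with fewer than $U/L$ neighbors, one at a time, as long as there are any. This removes fewer than $2U^2/L$ further edges, so some edges remain.

(2) At most $2U/D$ windows of length $D$ cover $\{1,\dots,U\}$. One of them is joined to $S$ by at least $D\#S/(2L)$ edges. For $u,u'$ in this window, let $n(u,u')$ be the number of their common neighbors in $S$. The Cauchy--Schwarz inequality gives $\sum_{u,u'}n(u,u')\ge D^2\#S/(4L^2)$. Hence $\sum_un(u,u_0)\ge D\#S/(4L^2)$ for some $u_0$. The terms smaller than $\#S/(8L^2)$ contribute at most $D\#S/(8L^2)$ in total, and every term is at most $\#S$. So at least $D/(8L^2)$ terms are not smaller than $\#S/(8L^2)$.
\end{proof}

\subsection{Freezing the centers on windows}\label{s:freeze}
In this subsection $L\ge256$ is an integer, $U\ge L^{27}$ and $\delta=L^{-26}$. We are given an $L$-robust graph $G$ and real numbers $\alpha_1,\dots,\alpha_U$ such that
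\begin{equation}\label{eq:standing}
\|v\alpha_u-u\alpha_v\|\le\delta\quad\text{and}\quad|\alpha_v|\le\delta\qquad\text{for all }(u,v)\in G.
\end{equation}
If $v$ is a common neighbor of two left vertices $u$ and $u'$, then \eqref{eq:standing} gives, for every $x\in\R$,
\begin{equation}\label{eq:two}
\big\|v\big((\alpha_u-ux)-(\alpha_{u'}-u'x)\big)-(u-u')(\alpha_v-vx)\big\|\le2\delta.
\end{equation}

For a positive integer $D$ we consider two properties. The first says that many centers are aligned. The second says that the centers are frozen on a dense part of a window.
\begin{itemize}
\item[$(\mathbf A_D)$] There are $x\in\R$ and a set $S$ of at least $U/(2L)$ right vertices such that
\[|\alpha_v-vx|\le L^{-10}/D\qquad\text{for all }v\in S.\]
\item[$(\mathbf F_D)$] There are $x'\in\R$ with $|x'|\le L\delta/U$, and a set $B$ of at least $L^{-13}D$ left vertices in a window of length $D$, such that
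\[\|(\alpha_u-ux')-(\alpha_{u'}-u'x')\|\le2L\delta/U\qquad\text{for all }u,u'\in B.\]
\end{itemize}

\begin{lem}\label{l:AF}
If $L^{16}<D\le U$, then $(\mathbf A_{D-1})$ implies $(\mathbf F_D)$.
\end{lem}
\begin{proof}
Let $x$ and $S$ be as in $(\mathbf A_{D-1})$. For $v\in S$ and $u,u'$ in a window of length $D$,
\begin{equation}\label{eq:small}
|(u-u')(\alpha_v-vx)|\le L^{-10}.
\end{equation}
Let $u_0$ and $B_0$ be the vertex and the set provided by Lemma \ref{l:graph} (2) for $S$ and $D$. For $u\in B_0$, put
\[\theta_u=(\alpha_u-ux)-(\alpha_{u_0}-u_0x).\]
The vertices $u$ and $u_0$ have at least $U/(16L^3)\ge L^{-4}U$ common neighbors $v\in S$. Each of them satisfies $\|v\theta_u\|\le2L^{-10}$, by \eqref{eq:two} and \eqref{eq:small}. Apply Lemma \ref{l:Vin} (2) in the window $\{1,\dots,U\}$, with $\sigma=L^{-4}$ and $\kappa=4L^{-10}$. It shows that $\theta_u$ lies within $32L^{-2}/U\le1/(8U)$ of a fraction with denominator at most $2L^4$. Modulo $1$ there are at most $4L^8$ such fractions. Hence there is $B_1\subset B_0$ with $\#B_1\ge\#B_0/(4L^8)$ and
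\[\|\theta_u-\theta_{u'}\|\le\frac1{4U}\qquad\text{for all }u,u'\in B_1.\]

Every element of $B_1$ has at least $\#S/(8L^2)$ neighbors in $S$. So, for some $v_0\in S$, the set $B$ of neighbors of $v_0$ in $B_1$ satisfies
\[\#B\ge\frac{\#B_1}{8L^2}\ge\frac D{256L^{12}}\ge L^{-13}D.\]
Put $x'=\alpha_{v_0}/v_0$. Since $v_0\ge U/L$, we have $|x'|\le L\delta/U$.

Let $u,u'\in B$ and $t=\langle\theta_u-\theta_{u'}\rangle$. The real number
\[v_0t-(u-u')(\alpha_{v_0}-v_0x)\]
has absolute value at most $1/4+L^{-10}$ by \eqref{eq:small}, and lies within $2\delta$ of an integer by \eqref{eq:two}. Its absolute value is therefore at most $2\delta$. Dividing by $v_0$ gives
\[|t-(u-u')(x'-x)|\le2L\delta/U.\]
Finally, $t-(u-u')(x'-x)$ is congruent to $(\alpha_u-ux')-(\alpha_{u'}-u'x')$ modulo $1$.
\end{proof}

In the opposite direction, we use all the neighbors of $B$, and not only those in the previous set $S$. This restores the density.

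\begin{lem}\label{l:FA}
If $L^{16}<D\le U$, then $(\mathbf F_D)$ implies $(\mathbf A_D)$.
\end{lem}
\begin{proof}
Let $x'$ and $B$ be as in $(\mathbf F_D)$, and let $S$ be the set of right vertices with at least $\#B/(2L)$ neighbors in $B$. At least $U\#B/L$ edges leave $B$, and at most $U\#B/(2L)$ of them end outside $S$. Hence $\#S\ge U/(2L)$.

Fix $v\in S$ and put $\theta=\alpha_v-vx'$. Then $|\theta|\le\delta+L\delta\le2L\delta$. If $u,u'\in B$ are neighbors of $v$, then \eqref{eq:two} and $(\mathbf F_D)$ give
\[\|(u-u')\theta\|\le2\delta+2L\delta\le4L\delta.\]
Apply Lemma \ref{l:Vin} (1) to the neighbors of $v$ in $B$, with $\sigma=L^{-14}/2$ and $\kappa=4L\delta=4L^{-25}$. We get
\[|\alpha_v-vx'|\le\frac{32L^{-11}}D\le\frac{L^{-10}}D.\qedhere\]
\end{proof}

\begin{lem}\label{l:linear}
There are $x\in\R$, an integer $1\le b\le2L^3$, a left vertex $u$, and a set $S_1$ of at least $L^{-3}U$ neighbors of $u$, such that
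\[\|b(\alpha_w-wx)\|\le\frac1{4U}\qquad\text{for all }w\in S_1\cup\{u\}.\]
\end{lem}
\begin{proof}
By \eqref{eq:standing}, property $(\mathbf A_D)$ holds for $D=L^{16}$, with $x=0$ and $S$ the set of all right vertices. By induction, Lemmas \ref{l:AF} and \ref{l:FA} give $(\mathbf A_U)$. Let $x$ and $S$ be as in $(\mathbf A_U)$.

At least $U\#S/L$ edges end in $S$. So some left vertex $u$ has a set $S_1$ of at least $\#S/L\ge L^{-3}U$ neighbors in $S$. For $v\in S_1$,
\[\|v(\alpha_u-ux)\|\le\|v\alpha_u-u\alpha_v\|+u|\alpha_v-vx|\le2L^{-10}.\]
Lemma \ref{l:Vin} (2), with $\sigma=L^{-3}$ and $\kappa=4L^{-10}$, provides $b\le2L^3$ such that $\|b(\alpha_u-ux)\|\le32L^{-4}/U$. For $v\in S_1$ we have $|b(\alpha_v-vx)|\le2L^{-7}/U$. Both bounds are smaller than $1/(4U)$.
\end{proof}

\subsection{End of the proof of Proposition \ref{p:key}}
We may assume that $\cp\ne\emptyset$. Since $\#\cp\le U^2$, the integer $K=\lceil U^2/\#\cp\rceil$ satisfies $U^2/K\le\#\cp\le2U^2/K$. Put
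\[L_0=3K\qquad\text{and}\qquad L=24L_0^4=1944K^4.\]
It suffices to prove that $\eps+U^{-1}>L^{-27}$, because this gives $1/K<7(\eps+U^{-1})^{1/108}$. Suppose the contrary. Then $\eps\le L^{-27}$ and $U\ge L^{27}$.

For each $(u,y)\in\cp$, choose one $v$ as in the definition of $\cp$. Two different points $y,y'$ with the same $u$ receive different values of $v$. Otherwise $y-y'=k/u$ with $u\nmid k$ and $\|vk/u\|\le2\eps/u<1/u$, contradicting $\gcd(u,v)=1$. The pairs $(u,v)$ thus form a graph with $\#\cp\ge3U^2/L_0$ edges. Its edges satisfy \eqref{eq:relation}, and distinct edges at a left vertex $u$ come from distinct points $y$. By Lemma \ref{l:graph} (1), it contains an $L_0$-robust graph $G_0$.

We next reduce to the situation of Section \ref{s:freeze}. Apply Lemma \ref{l:graph} (2) to $G_0$, with $D=16L_0^2$ and with $S$ the set of all right vertices. The resulting set $B$ has at least two elements. So there are left vertices $u_1<u_2$, with $h_0:=u_2-u_1<16L_0^2$, that have a set $S_0$ of at least $U/(8L_0^3)$ common neighbors. Put
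\[\theta=\gamma_{u_2}-\gamma_{u_1}\qquad\text{and}\qquad\alpha_w=\langle h_0\gamma_w-w\theta\rangle\quad(1\le w\le U).\]
By \eqref{eq:relation}, we have $|\alpha_v|\le2\eps$ for $v\in S_0$, and $\|v\alpha_u-u\alpha_v\|\le h_0\eps$ for $(u,v)\in G_0$. At least $U^2/(8L_0^4)=3U^2/L$ edges of $G_0$ end in $S_0$. These edges contain an $L$-robust graph $G$, which satisfies \eqref{eq:standing} with $\delta=L^{-26}$.

Let $x$, $b$, $u$ and $S_1$ be given by Lemma \ref{l:linear}. With $h=bh_0\le L^4$ and $\xi=b(\theta+x)\in\T$, its conclusion reads
\begin{equation}\label{eq:line}
\|h\gamma_w-w\xi\|\le\frac1{4U}\qquad\text{for all }w\in S_1\cup\{u\}.
\end{equation}
For $v\in S_1$, let $y_v$ be the point from which the edge $(u,v)$ comes. Thus $uy_v=\gamma_u$ and $\|vy_v-\gamma_v\|\le\eps/u$. Let $z$ be a real representative of $hy_v-\xi$. By \eqref{eq:line} and $h\eps\le1/4$, there are integers $a,a'$ such that
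\[uz=a+e,\quad vz=a'+e',\qquad|e|\le\frac1{4U},\quad|e'|\le\frac1{4U}+\frac1{4u}.\]
The integer $va-ua'=ue'-ve$ has absolute value at most $3/4$, so it is zero. As $\gcd(u,v)=1$, it follows that $u\mid a$. Hence
\[\|hy_v-\xi\|\le\frac{|e|}u\le\frac1{4u}\qquad\text{for all }v\in S_1.\]
The points $hy_v$ differ from one another by multiples of $1/u$, so they all coincide. But the points $y_v$ are distinct, and multiplication by $h$ is $h$-to-one on $\T$. Therefore $L^{-3}U\le\#S_1\le h\le L^4$, which contradicts $U\ge L^{27}$. This proves Proposition \ref{p:key}, and with it Theorem \ref{t:main}.\qed

\section{Proofs of Theorems \ref{t:conj}--\ref{t:skew}}\label{s:cor}
In each of these theorems the volumes of the targets are non-increasing. In the divergence case we apply Theorem \ref{t:main} (2) with $\varphi(q)=\lm^d(H_q)$. The main term in \eqref{eq:main} is then $\Phi(Q)$, and it dominates the error term.

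\begin{proof}[Proof of Theorems \ref{t:conj} and \ref{t:shapes}]
Take the maps $\bg_q$ to be constant. The hyperrectangle $\prod_{i=1}^d(-\psi_i(q),\psi_i(q))$ is solid and has volume $2^d\psi_1(q)\cdots\psi_d(q)$. This gives Theorem \ref{t:shapes} (1) and, for $d=1$, Theorem \ref{t:conj}. The hyperboloid
\[\{\bz\in[-1/2,1/2]^d:|z_1\cdots z_d|<\delta_q\}\]
is also solid, and it decreases with $q$. Its volume is
\[2^d\delta_q\sum_{j=0}^{d-1}\frac1{j!}\Big(\log\frac1{2^d\delta_q}\Big)^j,\]
which is comparable to $\delta_q(-\log\delta_q)^{d-1}$. This gives Theorem \ref{t:shapes} (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:skew}]
Write $x_0=\alpha$ and $f_2=0$. We claim that
\[(T_\alpha^n\bx)_i-x_i=nx_{i-1}-\gamma_{n,i}(x_0,\dots,x_{i-2})\qquad(1\le i\le d)\]
for suitable Borel maps $\gamma_{n,i}$. For $i=1$ this holds with $\gamma_{n,1}=0$. For $i\ge2$,
\[(T_\alpha^n\bx)_i-x_i-nx_{i-1}=\sum_{k=0}^{n-1}\Big((T_\alpha^k\bx)_{i-1}-x_{i-1}+f_i\big((T_\alpha^k\bx)_1,\dots,(T_\alpha^k\bx)_{i-2}\big)\Big).\]
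By induction on $i$, the right side depends only on $x_0,\dots,x_{i-2}$, which proves the claim.

Let $\bx'=(x_0,\dots,x_{d-1})$. The condition $T_\alpha^n\bx\in\bx+H_n$ now reads $n\bx'\in\bg_n(\bx')+H_n$, where $\bg_n$ is triangular. The result follows from Theorem \ref{t:main} and Fubini's theorem.
\end{proof}

\section{Hausdorff measure of $W(\psi,\{\gamma_q\})$}\label{s:Hausdorff}
Put $\rho_q=(\psi(q)/q)^s$, so that the series in Theorem \ref{t:Hausdorff} is $\sum q\rho_q$. The set $W(\psi,\{\gamma_q\})$ is the $\limsup$ of the balls $B(y,\psi(q)/q)$, where $q\in\N$ and $y\in X_q$.

\subsection{Convergence part}
For each $N$, the balls with $q\ge N$ cover $W(\psi,\{\gamma_q\})$. The sum of the $s$-th powers of their diameters is at most $2\sum_{q\ge N}q\rho_q$. If the series converges, this tends to $0$, and so $\mathcal H^s(W(\psi,\{\gamma_q\}))=0$.

\subsection{Divergence part}
We use the following case of the mass transference principle of Beresnevich and Velani.

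\begin{thm}[\cite{BV}]\label{t:MTP}
Let $0<s<1$, and let $B(y_j,r_j)$ be balls in $\T$ with $r_j\to0$. If $\limsup B(y_j,r_j^s)$ has full Lebesgue measure, then $\mathcal H^s(\limsup B(y_j,r_j))=\infty$.
\end{thm}

The function $q\rho_q$ need not be monotonic, so we apply Theorem \ref{t:main} with a majorant. For $k\ge1$, put $a_k=\frac12\min\{1,4^k\rho_{2^k}\}$. Since $\rho_q$ is non-increasing and $\sum q\rho_q=\infty$, we have $\sum a_k=\infty$. Let $H_1=\emptyset$ and $\varphi(1)=1$, and for $2^{k-1}<q\le2^k$ let
\[H_q=(-2^{-k}a_k,\,2^{-k}a_k)\qquad\text{and}\qquad\varphi(q)=2\sum_{j\ge k}2^{-j}a_j.\]
Then $\varphi$ is non-increasing and $\lm(H_q)\le\varphi(q)\le1$. Moreover,
\[\sum_{q\le2^n}\lm(H_q)=\sum_{k\le n}a_k\qquad\text{and}\qquad\Phi(2^n)\le2+2\sum_{k\le n}a_k.\]
By \eqref{eq:main}, almost every $x$ satisfies $qx\in\gamma_q+H_q$ for infinitely many $q$. For such a $q$ with $2^{k-1}<q\le2^k$, the distance from $x$ to $X_q$ is less than
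\[2^{1-2k}a_k\le\rho_{2^k}\le\rho_q.\]
Hence the $\limsup$ of the balls $B(y,\rho_q)$ with $y\in X_q$ has full measure. Theorem \ref{t:MTP} gives $\mathcal H^s(W(\psi,\{\gamma_q\}))=\infty$, and Theorem \ref{t:Hausdorff} is proved.\qed

\end{document}
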